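\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}

\title{Hamiltonian spectral invariants on surfaces\\ are carried by an unlinked set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every Hamiltonian on a closed surface of positive genus, autonomous or not, all the spectral invariants with rational coefficients are carried by a single maximal unlinked set of fixed points. The spectral norm is exactly the oscillation of the action on this set. This proves one inequality in a formula conjectured by Le Calvez. We show that the other inequality is false, and we give a negative answer to the question ``$c=\cN$?'' of Humili\`ere, Le Roux and Seyfaddini.

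The proof rests on a rigidity property of the whole Floer barcode: the two orbits at the ends of a bar are parallel strands of the braid which they form with the ends of all the longer bars. We also deduce that the braid formed by the ends of the bars longer than $\eps$ survives generic perturbations of any Hofer size less than $\eps$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(\Sigma,\omega)$ be a closed connected symplectic surface of genus $g\geq1$. To a Hamiltonian $H$ and a non-zero class $a\in H_*(\Sigma)$, Floer theory associates the action level $c(a,H)$ at which $a$ first becomes visible. These \emph{spectral invariants} go back to Viterbo \cite{Vi} and Schwarz \cite{Sc}, and the difference
\[
\gamma(\phi^1_H)=c([\Sigma],H)-c(\pt,H)
\]
is the \emph{spectral norm}. We use rational coefficients throughout.

Each spectral invariant is the action of a contractible fixed point of $\phi_H^1$, but the construction says very little about which one. Le Calvez's theory of transverse foliations \cite{LC05} selects fixed points in a different way. A set of contractible fixed points is \emph{unlinked} if the Hamiltonian isotopy is homotopic, with fixed ends, to an isotopy of diffeomorphisms fixing each point of the set. Every maximal unlinked set is the singular set of a foliation transverse to the dynamics.

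Humili\`ere, Le Roux and Seyfaddini \cite{HLS} proposed that the two selections are related. They defined $\cN(H)=\inf_X\sup_X\A_H$, where $X$ runs over the sets which are maximal among unlinked sets of fixed points with non-positive rotation number. They proved that $c([\Sigma],H)=\cN(H)$ when $H$ is autonomous and asked whether this holds in general. They also recorded the conjecture of Le Calvez which started their work:
\begin{equation}\label{eq:LC}
\gamma(\phi_H^1)\overset{?}{=}\inf\Big\{\sup_X\A_H-\inf_X\A_H\ :\ X\text{ maximal unlinked}\Big\}.
\end{equation}

The main progress since then is due to Connery-Grigg \cite{CG}. He built transverse foliations out of Floer cylinders. He also introduced a variant $c_{im}$ of the spectral invariant and computed it in terms of positive braids. In the other direction, Joly \cite{Jo} built barcodes out of transverse foliations. These works leave open whether the fixed points which carry $c([\Sigma],H)$ and $c(\pt,H)$ are unlinked. We prove that they are, as a consequence of a topological constraint on all the bars of the Floer barcode.

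\subsection{Spectral invariants and unlinked sets}

Our main result needs no autonomy or non-degeneracy assumption.

\begin{theo}\label{theo:main}
For every smooth Hamiltonian $H$ on $\Sigma$ there is a maximal unlinked set $X$ of $\phi_H^1$ such that every spectral invariant $c(a,H)$ is the action of a point of $X$, and
\[
c([\Sigma],H)=\max_X\A_H,\qquad c(\pt,H)=\min_X\A_H .
\]
In particular $\gamma(\phi_H^1)=\max_X\A_H-\min_X\A_H$.
\end{theo}

Thus the spectral norm is always the area which flows through an arc joining two points left fixed by a suitable isotopy. Theorem~\ref{theo:main} gives the inequality $\geq$ in \eqref{eq:LC}. However, the set $X$ cannot in general be found by taking an infimum.

\begin{prop}\label{prop:counter}
On every $\Sigma$, formula \eqref{eq:LC} fails for some autonomous Hamiltonian, and there is a Hamiltonian $H$ with $\cN(H)<c([\Sigma],H)$. Both statements hold over any coefficient field.
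\end{prop}

\subsection{The braid of a barcode}

Let $P(H)$ be the set of contractible 1--periodic orbits of $H$, which we identify with the contractible fixed points. Their graphs form a closed braid in $S^1\times\Sigma$. Call $H$ \emph{simple} if these orbits are non-degenerate and have distinct actions. Each orbit is then an end of exactly one bar of the Floer barcode \cite{PS,UZ}. A finite bar has two ends. Each of the $2g+2$ infinite bars has one, and the actions of these last orbits are the spectral invariants. We write $P^\eps(H)$ for the set of ends of the bars of length $>\eps$, and $P^\infty(H)$ for the set of ends of the infinite bars.

\begin{theo}\label{theo:bars}
Let $H$ be simple, and let $u,v$ be the upper and lower ends of a bar of finite length $\beta$. Then the graph of $v$ can be moved, in the complement of the graphs of $P^\beta(H)\cup\{u\}$, to a small push-off of the graph of $u$. In particular, $u$ and $v$ are Nielsen equivalent fixed points of $\phi_H^1$ on $\Sigma\setminus P^\beta(H)$.
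\end{theo}

We will see that $P^\infty(H)$ is a trivial braid. The barcode, read from its longest bar to its shortest, is therefore a recipe for building the braid of all contractible fixed points: each finite bar inserts one doubled strand, as a saddle-node bifurcation would. For generic $H$, the set $X$ of Theorem~\ref{theo:main} is obtained by going through the bars in this order and keeping those which are unlinked with the ones already kept.

\subsection{Further consequences}

\subsubsection*{Braid stability with an optimal radius.}
Alves and Meiwes \cite{AM} proved that a braid of non-degenerate orbits survives sufficiently Hofer-small perturbations; see also Hutchings \cite{Hu} and Morabito \cite{Mo}. Grunder \cite{Gr} recently obtained a stability radius in terms of the minimal energy of certain tuples of Floer cylinders, divided by the number of strands. For the braids $P^\eps(H)$ we obtain a radius which can be read from the barcode and does not depend on the number of strands. Put $\|H\|=\int_0^1\osc H_t\,dt$.

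\begin{theo}\label{theo:stability}
Let $H$ and $K$ be simple, and suppose that $\delta=\|H-K\|<\eps$. Then the braid $P^\eps(H)$ is isotopic to a sub-braid of $P^{\eps-\delta}(K)$.
\end{theo}

Small Morse functions show that the radius $\eps$ is optimal: a bump which creates a bar of length $\beta$ is removed by a perturbation of oscillation slightly larger than $\beta$.

\subsubsection*{Forced fixed points are persistent.}
The two ends of a bar have opposite fixed point indices, so Theorem~\ref{theo:bars} immediately gives the following.

\begin{corol}
Let $H$ be simple and $Q\subset P^\eps(H)$. Every Nielsen class of contractible fixed points of $\phi_H^1$ on $\Sigma\setminus Q$ whose total index is non-zero meets $P^\eps(H)$.
\end{corol}

\subsection{An overview of the proof}

Let $C$ be the Floer complex of $H$, and let $L$ be the operator on $C\otimes C$ which multiplies $x\otimes y$ by the linking number of $x$ and $y$. Linking numbers are monotone along gradient trajectories of the action. This principle is used in \cite{LC91,HWZ,CG}, and Morabito \cite{Mo} formulates it as a filtration of $C\otimes C$. Our new observation is that $L$, combined with the exchange of the two factors, is the leading term of a \emph{chain map} which respects the action filtration.

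Indeed, $\partial L-L\partial$ counts intersection points of pairs of Floer cylinders. Open such a point into a slit, glue the two cylinders crosswise along it, and let the slit grow around the time circle. When it has gone all the way round we see two intersecting cylinders again, but their outputs have been exchanged. This cobordism provides the correction term. The idea resembles the proof of associativity of the quantum product, and also the exchange of segments in Aubry's crossing lemma \cite{AL}.

A filtered chain map which is diagonal to leading order has the same leading coefficient at both ends of a bar. Applied to $C\otimes C$, this shows that the two ends of a bar of $C$ have equal linking numbers with the ends of every longer bar. Positivity of intersections turns these equalities into Theorem~\ref{theo:bars}. Theorem~\ref{theo:stability} then follows by a bifurcation argument. For Theorem~\ref{theo:main} we also use Nielsen theory and the foliations of \cite{CG}.

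Linking numbers appear here as eigenvalues, which is why we work in characteristic zero. We do not prove Theorems \ref{theo:main}, \ref{theo:bars} and \ref{theo:stability} over the field $\Z_2$ used in \cite{HLS}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects known facts. The chain map is constructed in Section~\ref{sec:chain}. Theorems \ref{theo:bars}, \ref{theo:stability} and \ref{theo:main} are proved in Sections \ref{sec:bars}, \ref{sec:stability} and \ref{sec:main} respectively. Section~\ref{sec:counter}, which is independent of these proofs, contains the counter-examples.

\section{Preliminaries: braids, cylinders and barcodes}\label{sec:prelim}

We follow the conventions of \cite{HLS}. Thus $\omega(X_H,\cdot)=-dH$, the action $\A=\A_H$ of a contractible loop is the integral of $H$ along it minus the area of a capping disk, and the Conley--Zehnder index $\mu$ is the Morse index for $C^2$--small Morse functions. After reparametrizing time we may assume that $H$ is defined on $S^1\times\Sigma$. A non-degenerate orbit has fixed point index $(-1)^\mu$.

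We call $H$ \emph{generic} if all the fixed points of $\phi_H^1$ are non-degenerate and, for $x,y\in P(H)$ possibly equal, the sum $\A(x)+\A(y)$ determines the unordered pair $\{x,y\}$. Generic Hamiltonians are simple. They are $C^\infty$--dense, because the actions of the orbits can be changed independently by adding constants to $H$ near their graphs.

\subsection{Braids and unlinked sets}

A \emph{braid} is a finite set of loops $S^1\to\Sigma$ with disjoint graphs. An \emph{isotopy} of braids is a homotopy through braids, and a braid is \emph{trivial} if it is isotopic to a set of constant loops. Given a braid $Q$, we write $x\sim_Qy$ if the loops $x,y$ are homotopic through loops whose graphs avoid those of $Q$. For periodic orbits, this is Nielsen equivalence on $\Sigma\setminus Q$.

If $x,y$ are contractible loops with disjoint graphs, their \emph{linking number} $\ell(x,y)$ is the intersection number, in $D^2\times\Sigma$, of the graphs of two capping disks. It is symmetric, and it is well defined since $\pi_2(\Sigma)=0$. In a chart it is the winding number of $x-y$. If $w,w'$ are homotopies from $x,x'$ to $y,y'$, the intersection number of their graphs is
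\begin{equation}\label{eq:intersection}
w\cdot w'=\ell(y,y')-\ell(x,x').
\end{equation}
For $k\in\Z$ we denote by $x^k$ a small push-off of $x$ along a vector field with winding number $k$ in the trivialization given by a capping disk. Then $\ell(x,x^k)=k$.

We will use the following facts.
\begin{itemize}
\item[(U1)] A finite subset of $P(H)$ is unlinked if and only if it is a trivial braid. An arbitrary subset is unlinked if and only if all its finite subsets are.
\item[(U2)] Let $Y$ be finite and unlinked, and let $I$ be an isotopy fixing $Y$ as in the definition. For $x\in P(H)\setminus Y$, the set $Y\cup\{x\}$ is unlinked if and only if the trajectory of $x$ under $I$ is contractible in $\Sigma\setminus Y$.
\item[(U3)] If $Y$ is a trivial braid, $x\in Y$ and $y\sim_Yx^0$, then $Y\cup\{y\}$ is trivial.
\end{itemize}
For (U1) see \cite[Section 2.1]{HLS}. Fact (U2) follows from the homotopy exact sequence of the fibration which forgets one point of a configuration, since the configuration spaces of $\Sigma$ are aspherical. For (U3), carry the push-off along an isotopy which makes $Y$ constant.

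\subsection{Floer cylinders}

Let $H$ be generic and $P=P(H)$. Fix a regular loop $J_t$ of compatible almost complex structures. A \emph{Floer cylinder from $x$ to $y$} is a solution $w$ of
\[
\partial_sw+J_t(\partial_tw-X_H)=0
\]
on $Z=\R\times S^1$ such that $w_s=w(s,\cdot)$ tends to $x$ as $s\to-\infty$ and to $y$ as $s\to+\infty$. Both $\A$ and $\mu$ strictly decrease from $x$ to $y$, unless $w$ is independent of $s$, in which case we call it \emph{trivial}. The differential $\partial$ of $C=\Q\langle P\rangle$ counts the cylinders of index difference one up to translation, with signs given by coherent orientations \cite{FH}.

For $m\in\Z$ put
\[
\kappa(m)=\lceil -m/2\rceil=\lfloor (1-m)/2\rfloor ,
\]
so that $\kappa(m)=0$ exactly when $m\in\{0,1\}$. The next lemma is standard; see \cite{HWZ}, \cite[Section 3]{CG} and \cite[Appendix]{Mo}.

\begin{lemma}\label{lem:positivity}
Let $w$ be a non-trivial Floer cylinder from $x$ to $y$.
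\begin{enumerate}
\item For $z\in P\setminus\{x,y\}$ we have $\ell(x,z)\leq\ell(y,z)$, with equality if and only if $w(s,t)\neq z(t)$ for all $(s,t)$.
\item Suppose that $\mu(x)=\mu(y)+1$, and let $\kappa=\kappa(\mu(y))$. Then $\ell(x,y)=\kappa$, we have $w(s,t)\neq x(t)$ for all $(s,t)$, and $w_s$ is a push-off $x^\kappa$ for $s\ll0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Graphs of Floer cylinders are pseudo-holomorphic in $Z\times\Sigma$, so distinct ones intersect positively. With \eqref{eq:intersection} this gives the first point. By the asymptotic formula for $w$ and the winding bounds for eigenfunctions of the asymptotic operators, $w_s$ is a push-off $x^a$ for $s\ll0$ and a push-off $y^b$ for $s\gg0$, where
\[
a\geq\lceil(1-\mu(x))/2\rceil,\qquad b\leq\lfloor(1-\mu(y))/2\rfloor .
\]
Intersecting $w$ with the trivial cylinders at $x$ and $y$ gives $a\leq\ell(x,y)\leq b$, with equalities only if there are no intersections. When $\mu(x)=\mu(y)+1$ both bounds equal $\kappa$.
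\end{proof}

We will need the following part of the first two theorems of \cite{CG}, where the index is shifted by one with respect to ours.

\begin{theo}[Connery-Grigg]\label{theo:CG}
Let $X\subset P$ be maximal among the unlinked sets of orbits with index in $\{0,1,2\}$. Then the curves $s\mapsto w(s,0)$, where $w$ runs over the non-trivial Floer cylinders between orbits of $X$, are the regular leaves of a singular foliation of $\Sigma$ with singular set $X$. This foliation is the one given by the gradient flow of some Morse function.
\end{theo}

The leaves are in bijection with these cylinders up to translation. Indeed, the cylinders project to the leaves of a foliation of $S^1\times\Sigma$ \cite{CG}. If two of them have the same projection, then after a translation their graphs have a non-isolated intersection, and so they coincide.

\subsection{Barcodes}\label{sec:barcodes}

We recall how the normal form of Barannikov \cite{Ba} is obtained by Gaussian elimination. Put $P_0=P$ and $\partial_0=\partial$. Suppose that $\partial_{k-1}\neq0$ is a differential on $\Q\langle P_{k-1}\rangle$ which strictly decreases the action. Among the pairs $(u,v)$ with $n=\langle\partial_{k-1}u,v\rangle\neq0$, let $(u_k,v_k)=(u,v)$ be the one for which the gap $\A(u)-\A(v)$ is smallest. Put $P_k=P_{k-1}\setminus\{u,v\}$.

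Replace $v$ by $\frac1n\partial_{k-1}u$, and each $x\in P_k$ by $x-\frac1n\langle\partial_{k-1}x,v\rangle u$. By minimality of the gap, this only adds terms of lower action to each generator. It splits off an acyclic summand of rank two, and the differential of the remaining summand is
\begin{equation}\label{eq:gauss}
\langle\partial_kx,y\rangle=\langle\partial_{k-1}x,y\rangle-\tfrac1n\langle\partial_{k-1}x,v\rangle\langle\partial_{k-1}u,y\rangle,\qquad x,y\in P_k .
\end{equation}
All the gaps of $\partial_k$ are larger than $\A(u)-\A(v)$.

The process stops with $\partial_m=0$. The finite bars, in increasing order of length, have ends $(u_1,v_1),\dots,(u_m,v_m)$. The set $P_k$ consists of the ends of the bars longer than the $k$-th one, and $P_m=P^\infty(H)$. We also obtain a \emph{normal basis} $(e_x)_{x\in P}$ of $C$. Here $e_x$ is $x$ plus terms of lower action, $\partial e_{u_k}$ is a non-zero multiple of $e_{v_k}$, and the other $e_x$ are cycles.

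The barcode is continuous in $H$ for the bottleneck distance. Let $\beta_1(H)\geq\beta_2(H)\geq\cdots$ be the lengths of the finite bars, completed by zeros, and put $\beta_0=\infty$. Then \cite{PS,UZ}
\begin{equation}\label{eq:lipschitz}
|\beta_j(H)-\beta_j(K)|\leq\|H-K\|\qquad(j\geq1),
\end{equation}
so the $\beta_j$ extend continuously to all Hamiltonians.

\section{The linking number as a chain map}\label{sec:chain}

Give $C\otimes C$ its usual differential, again denoted by $\partial$, and the action $\A(x\otimes y)=\A(x)+\A(y)$. The exchange $\sigma(x\otimes y)=(-1)^{\mu(x)\mu(y)}y\otimes x$ is a chain map.

\begin{prop}\label{prop:chain}
Let $H$ be generic. There is a chain map $\Lambda:C\otimes C\to C\otimes C$ of degree zero which does not increase the action and satisfies, for all $x\neq y$ in $P$,
\[
\Lambda(x\otimes y)=\ell(x,y)\,(x\otimes y\pm y\otimes x)+\text{terms of strictly lower action}.
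\]
\end{prop}

The analysis involved is the usual one for Floer equations on genus zero curves with at most one node. We refer to \cite{PSS} and \cite[Chapters 8, 10 and 12]{MS} for transversality, compactness and gluing. Since $\pi_2(\Sigma)=0$, there is no bubbling.

\begin{proof}
\textbf{Step I: pairs of intersecting cylinders.}
Let $\psi$ be a diffeomorphism of $\Sigma$ close to the identity. Consider the triples $(\tau,w_1,w_2)$, where $\tau\in S^1$ and $w_i$ is a parametrized, possibly trivial, Floer cylinder from $x_i$ to $y_i$, such that
\begin{equation}\label{eq:match}
w_1(0,\tau)=\psi(w_2(0,\tau)).
\end{equation}
By Sard's theorem we can choose $\psi$ so that this condition is cut out transversally. The solutions then form a manifold of dimension $\sum\mu(x_i)-\sum\mu(y_i)-1$. In particular there is no solution with both $w_i$ trivial. Hence the loops $x$ and $\psi\circ y$ have disjoint graphs for all $x,y\in P$, and we may define
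\[
L(x\otimes y)=\ell(x,\psi\circ y)\,x\otimes y .
\]
For $x\neq y$ the coefficient is $\ell(x,y)$.

Let $D$ be the operator of degree $-1$ which counts the isolated solutions of \eqref{eq:match}. For such a solution, $W=(w_1,w_2)$ is a Floer cylinder of index one in $\Sigma\times\Sigma$, and so it is a translate of one of the cylinders counted by $\partial$. The solutions given by the translates of a fixed $W$ correspond to the points $(s,\tau)$ where $w_1=\psi\circ w_2$. Up to an overall convention, each is counted with the sign of $W$ times the sign of this intersection. By \eqref{eq:intersection}, their total contribution is the sign of $W$ times $\ell(y_1,\psi\circ y_2)-\ell(x_1,\psi\circ x_2)$. Therefore
\begin{equation}\label{eq:D}
D=\pm(\partial L-L\partial).
\end{equation}

\medskip\noindent
\textbf{Step II: a family of domains.}
For $\lambda=(\tau,r)\in S^1\times[-1,2]$ we define a connected curve $S_\lambda$ with a holomorphic map $\pi:S_\lambda\to Z$ of degree two. Start with two copies of $Z$. The negative and positive ends of the $i$-th copy are called the $i$-th input and the $i$-th output.
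\begin{itemize}
\item For $r\leq0$, join the two copies by a node at $(0,\tau)$.
\item For $0<r<1$, cut both copies along the slit $\{0\}\times[\tau,\tau+r]$ and glue them crosswise. This gives a sphere with four punctures, branched over the two ends of the slit.
\item For $r\geq1$, take the curve of the first item and exchange the labels of its outputs.
\end{itemize}
In a holomorphic coordinate $\zeta$ centered at the middle of a short slit, the cover has equation $(\xi-\zeta)(\xi+\zeta)=r^2/4$. Thus, for small $r>0$, it is the standard smoothing of the node with a real gluing parameter. Gluing crosswise along a slit gives the same curve as gluing crosswise along the complementary arc of $\{0\}\times S^1$, with the outputs exchanged. Hence the same description holds as $r\to1$, with limit the curve of the third item. All four ends carry the coordinates $(s,t)$ of $Z$, for every $\lambda$.

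\medskip\noindent
\textbf{Step III: the equations.}
Choose compatible almost complex structures $J^\lambda_{s,t}$, for $(s,t)\in Z$, which equal $J_t$ when $|s|\geq1$ and when $r\in\{-1,2\}$. For $r\in[0,1]$ we take them independent of $r$, and equal to $(\phi_H^t\circ(\phi_H^\tau)^{-1})_*J_\tau$ for $(s,t)$ near $(0,\tau)$. This family is fixed from now on, independently of $\psi$.

Next choose a path $\psi_r$ of diffeomorphisms close to the identity, equal to $\psi$ for $r\in\{-1,2\}$ and to the identity for $r\in[0,1]$. Finally, choose small 1--forms $K^\lambda$ on $S_\lambda$ with values in $C^\infty(\Sigma)$, supported in $\pi^{-1}([-2,-1]\times S^1)$ and vanishing for $r\in\{-1,2\}$.

We consider the pairs $(\lambda,w)$, where $w$ is a map from $S_\lambda$ to $\Sigma$ which is asymptotic to $x_1,x_2$ at the inputs and to $y_1,y_2$ at the outputs, and which solves
\[
(dw-X_H\otimes\pi^*dt-X_{K^\lambda})^{0,1}=0 .
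\]
Here $H$ and $J^\lambda$ are pulled back by $\pi$. On a nodal domain, $w$ stands for a pair $(w_1,w_2)$, numbered by the inputs, with $w_1(0,\tau)=\psi_r(w_2(0,\tau))$.

The space of such pairs has virtual dimension $\sum\mu(x_i)-\sum\mu(y_i)$. Indeed, the two parameters compensate for the Euler characteristic $-2$ of a smooth domain, or for the codimension two condition at a node. The region where $K^\lambda$ may be chosen freely meets every component of $S_\lambda$. For a generic choice of $K$, these spaces and their restrictions to $r=0$ and $r=1$ are therefore cut out transversally. At $r=-1$ and $r=2$ this holds by Step I.

For $r\in\{-1,0,1,2\}$, let $D_r$ count the isolated solutions over the circle $S^1\times\{r\}$. Then $D_{-1}=D$ and $D_2=\pm\sigma D$. These four circles bound three annuli, and counting isolated solutions over each annulus gives an operator of degree zero. The ends of the one-dimensional spaces over an annulus are the configurations with one broken-off Floer cylinder, and the isolated solutions over its two boundary circles.

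For the middle annulus the last assertion uses gluing at a node. Near $\pi^{-1}(0,\tau)$, the substitution $w\mapsto\phi_H^\tau\circ(\phi_H^t)^{-1}\circ w$ turns our equation into the Cauchy--Riemann equation for the fixed structure $J_\tau$. So the usual gluing theorem applies. By Step II, each transverse nodal solution is the limit of exactly one end, and gluing is compatible with orientations.

Consecutive operators $D_r$ are thus chain homotopic, up to an overall sign. Adding the three homotopies with suitable signs and using \eqref{eq:D}, we obtain an operator $\Theta$ of degree zero and a sign $\eta=\pm1$ such that
\[
\partial\Theta-\Theta\partial=-(1+\eta\sigma)(\partial L-L\partial).
\]
Since $\sigma$ commutes with $\partial$, the operator $\Lambda=(1+\eta\sigma)L+\Theta$ is a chain map.

\medskip\noindent
\textbf{Step IV: the action.}
The connection $\pi^*(H\,dt)$ is flat and the domains have genus zero. The energy identity therefore gives
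\[
0\leq E(w)\leq\A(x_1\otimes x_2)-\A(y_1\otimes y_2)+O(\|K\|_{C^1}).
\]
The action takes finitely many values. Hence $\Theta$ does not increase it if $K$ is small.

It remains to see that, if $K$ is small enough and the $\psi_r$ are close enough to the identity, no solution has $x_1\neq x_2$ and $\A(x_1\otimes x_2)=\A(y_1\otimes y_2)$. Otherwise there is a sequence of such solutions with $K\to0$ and $\psi_r\to\mathrm{Id}$, and their energies tend to zero. Breaking requires a definite amount of energy. So a subsequence converges, in the sense of Gromov and Floer, to a continuous map $w:S_\lambda\to\Sigma$ with distinct inputs $x_1,x_2$ and with $dw=X_H\otimes\pi^*dt$. Such a map follows a single orbit on each component of $S_\lambda$. Since $S_\lambda$ is connected and distinct orbits have disjoint graphs, we get $x_1=x_2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{theo:bars}}\label{sec:bars}

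A $C^\infty$--small perturbation of a simple Hamiltonian changes the braid $P(H)$ by an isotopy. It preserves the pairing of orbits into bars and all strict inequalities between lengths of bars. We may therefore assume that $H$ is generic. We use the notation of Section~\ref{sec:barcodes}.

\subsection{Equality of linking numbers}

\begin{lemma}\label{lem:equal}
For every $k$ and every $z\in P_k$ we have $\ell(u_k,z)=\ell(v_k,z)$.
\end{lemma}

\begin{proof}
Write $(u,v)=(u_k,v_k)$ and $\partial e_u=n\,e_v$ with $n\neq0$. The element $e_x\otimes e_y$ is $x\otimes y$ plus terms of lower action, so the formula of Proposition~\ref{prop:chain} also holds in the basis $(e_x\otimes e_y)$. We compute the coefficient of $e_v\otimes e_z$ on both sides of
\[
\Lambda\partial(e_u\otimes e_z)=\partial\Lambda(e_u\otimes e_z).
\]

We have $\partial(e_u\otimes e_z)=n\,e_v\otimes e_z\pm e_u\otimes\partial e_z$. The bar of $z$ is longer than that of $u$, so the second term either vanishes or has action less than $\A(v)+\A(z)$. The coefficient on the left is thus $n\,\ell(v,z)$.

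At most two basis elements have a boundary which involves $e_v\otimes e_z$. One is $e_u\otimes e_z$. The other is $e_v\otimes e_{z'}$, in the case where $z$ is the lower end of a finite bar with upper end $z'$. As that bar is the longer one, $\A(v)+\A(z')>\A(u)+\A(z)$, and so $e_v\otimes e_{z'}$ does not occur in $\Lambda(e_u\otimes e_z)$. The coefficient on the right is thus $n\,\ell(u,z)$.
\end{proof}

\subsection{From linking numbers to isotopies}

We now show that the differentials $\partial_k$ inherit the positivity properties of $\partial$. Let $Q\subset P$, let $x,y\in Q$ satisfy $\mu(x)=\mu(y)+1$, and put $\kappa=\kappa(\mu(y))$. We write $x\succ_Qy$ if
\begin{itemize}
\item[(i)] $\ell(x,y)=\kappa$, and $\ell(x,z)\leq\ell(y,z)$ for all $z\in Q\setminus\{x,y\}$;
\item[(ii)] $y\sim_{E\cup\{x\}}x^\kappa$, where $E=\{z\in Q\setminus\{x,y\}:\ell(x,z)=\ell(y,z)\}$.
\end{itemize}
This relation persists when $Q$ is replaced by a subset containing $x$ and $y$.

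\begin{lemma}\label{lem:succ}
If $\langle\partial_kx,y\rangle\neq0$, then $x\succ_{P_k}y$.
\end{lemma}

\begin{proof}
For $k=0$ there is a Floer cylinder from $x$ to $y$, and we apply Lemma~\ref{lem:positivity}. Assume the result for $k-1$, and write $(u,v)=(u_k,v_k)$ and $\kappa=\kappa(\mu(v))$. Then $u\succ_{P_{k-1}}v$. By Lemma~\ref{lem:equal} the corresponding set $E$ is the whole of $P_k$, so that
\begin{equation}\label{eq:parallel}
\ell(u_k,v_k)=\kappa\qquad\text{and}\qquad v_k\sim_{P_k\cup\{u_k\}}u_k^{\kappa}.
\end{equation}

Suppose that $\langle\partial_kx,y\rangle\neq0$. If $\langle\partial_{k-1}x,y\rangle\neq0$ we are done. Otherwise \eqref{eq:gauss} shows that $x\succ_{P_{k-1}}v$ and $u\succ_{P_{k-1}}y$; in particular $\mu(y)=\mu(v)$. Using Lemma~\ref{lem:equal} we get, for $z\in P_k\setminus\{x,y\}$,
\[
\ell(x,z)\leq\ell(v,z)=\ell(u,z)\leq\ell(y,z),
\]
and also
\[
\kappa=\ell(v,x)=\ell(u,x)\leq\ell(y,x)\leq\ell(y,v)=\ell(y,u)=\kappa .
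\]
This proves (i). Let $E$ be the set in (ii) for the pair $x,y$ and $Q=P_k$. For $z\in E$ the first chain consists of equalities, and the second chain gives $\ell(u,x)=\ell(y,x)$. Hence each of the three homotopies in
\[
y\sim u^\kappa\sim v\sim x^\kappa,
\]
given respectively by $u\succ y$, by \eqref{eq:parallel} and by $x\succ v$, avoids $E\cup\{x\}$. This proves (ii).
\end{proof}

The induction establishes \eqref{eq:parallel} for every $k$, which is Theorem~\ref{theo:bars}.\qed

\section{Proof of Theorem \ref{theo:stability}}\label{sec:stability}

Call a smooth path $(H_s)_{s\in[0,1]}$ \emph{admissible} if $H_s$ is simple except for finitely many $s$, at each of which one of the following occurs:
\begin{itemize}
\item all the contractible orbits are non-degenerate, and exactly two of them have the same action;
\item all the actions are distinct, and exactly one orbit is degenerate, of birth-death type.
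\end{itemize}
By the standard transversality argument (see \cite{Oh}), any path with simple ends can be made admissible by a $C^\infty$--small perturbation with fixed ends.

If $H$ is simple and $\beta_j(H)>\beta_{j+1}(H)$, let $B_j(H)$ be the braid formed by the ends of the infinite bars and of the $j$ longest finite bars.

\begin{lemma}\label{lem:constant}
Let $(H_s)$ be admissible and $j\geq0$. If $\beta_j(H_s)>\beta_{j+1}(H_s)$ for all $s$ in an interval, then the braids $B_j(H_s)$, for $s$ in this interval with $H_s$ simple, are all isotopic.
\end{lemma}

\begin{proof}
It suffices to argue near a given $s_0$. The non-degenerate orbits of $H_{s_0}$ persist and move by an isotopy, which we use to identify them for nearby $s$. By continuity of the barcode and the gap assumption, the list of actions of $B_j(H_s)$ has the same limit, with multiplicities, as $s\to s_0$ from either side.

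The action of a birth-death orbit is not in this limit, since on one side of $s_0$ no orbit has an action close to it. Hence $B_j$ consists of the same orbits on both sides, except possibly in the following case: two orbits $x,y$ have the same action at $s_0$, and $B_j$ is $Q\cup\{x\}$ before $s_0$ and $Q\cup\{y\}$ after, with $x,y\notin Q$.

In this case, before $s_0$ the orbit $y$ is an end of a bar which is shorter than all the bars of $B_j$. Its other end $y'$ is not $x$, so this bar has positive length at $s_0$. It therefore persists after $s_0$, with ends $y'$ and one of $x,y$. Since $y$ now belongs to $B_j$, its ends are $y'$ and $x$. Theorem~\ref{theo:bars}, applied before and after $s_0$, gives $y\sim_Qy'$ and $x\sim_Qy'$. Thus $x\sim_Qy$, and the braids $Q\cup\{x\}$ and $Q\cup\{y\}$ are isotopic.
\end{proof}

\begin{corol}\label{cor:carriers}
If $H$ is simple, then $P^\infty(H)$ is unlinked.
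\end{corol}

\begin{proof}
Apply the lemma with $j=0$ to an admissible path from a $C^2$--small Morse function with distinct critical values to $H$, and use (U1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:stability}]
Choose $\eps'>\eps$ with $P^{\eps'}(H)=P^\eps(H)$, and then $\delta'$ with $\delta<\delta'<\delta+\eps'-\eps$. Perturb the linear path from $H$ to $K$ into an admissible path with $\|\partial_sH_s\|\leq\delta'$. Put $\eps(s)=\eps'-\delta's$, so that $\eps(s)>\eps-\delta>0$. Let $j(s)$ be the number of $j\geq1$ with $\beta_j(H_s)>\eps(s)$.

By \eqref{eq:lipschitz}, each function $\beta_j(H_s)-\eps(s)$ is continuous and non-decreasing. Hence $j(s)$ is non-decreasing and left-continuous, and it has finitely many jumps. Moreover $\beta_{j(s)}(H_s)>\eps(s)\geq\beta_{j(s)+1}(H_s)$ for every $s$.

Between two jumps, the isotopy class of $P^{\eps(s)}(H_s)=B_{j(s)}(H_s)$ is constant by Lemma~\ref{lem:constant}. At a jump $s_0$, apply the lemma with $j=j(s_0)$ on a neighborhood of $s_0$. It shows that the braid just before $s_0$ is isotopic to a sub-braid of the braid just after. Thus $P^\eps(H)$ is isotopic to a sub-braid of $P^{\eps(1)}(K)\subset P^{\eps-\delta}(K)$.
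\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

The proof has three stages. We construct $X$ for generic $H$, we locate the extreme values of the action on $X$, and we pass to the limit. Until Section~\ref{sec:limit}, $H$ is generic.

\subsection{Construction of the unlinked set}

We define sets $X_k\subset P_k$ by descending induction, starting from $X_m=P^\infty(H)$. Say that the $k$-th bar is \emph{accepted} if $X_k\cup\{v_k\}$ is unlinked. By \eqref{eq:parallel}, this is equivalent to $X_k\cup\{u_k\}$ being unlinked. Put $X_{k-1}=X_k\cup\{u_k,v_k\}$ if the bar is accepted, and $X_{k-1}=X_k$ if it is not. Finally put $X=X_0$, so that $X_k=X\cap P_k$.

\begin{lemma}\label{lem:X}
For every $k$, the set $X_k$ is maximal among the unlinked subsets of $P_k$, and its orbits have index in $\{0,1,2\}$.
\end{lemma}

\begin{proof}
For $k=m$ this follows from Corollary~\ref{cor:carriers}. Assume it for $k$. If the $k$-th bar is not accepted, the statement for $k-1$ is immediate. Suppose that it is accepted, and let $\kappa=\kappa(\mu(v_k))$. It suffices to prove that $\kappa=0$. Indeed, the indices of $u_k,v_k$ then lie in $\{0,1,2\}$, the set $X_{k-1}$ is unlinked by \eqref{eq:parallel} and (U3), and it is maximal because $X_k$ is.

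Suppose that $\kappa\neq0$. Let $p$ be the end of the bar which has even index, and $q$ the one which has odd index. The set $Y=X_k\cup\{p\}$ is unlinked; let $I$ be an isotopy fixing it. Let $\alpha$ be the free homotopy class in $\Sigma\setminus Y$ of the trajectory of $q$ under $I$. By (U2), $\alpha$ becomes trivial in $\Sigma\setminus X_k$. It is not trivial in $\Sigma\setminus Y$, because $\ell(p,q)=\kappa\neq0$.

Replace each point of $Y$ by its circle of tangent directions. The isotopy $I$ extends continuously to the resulting compact surface. The total index of the fixed points whose trajectories belong to a given free homotopy class is a homotopy invariant \cite{Ji}. For the non-trivial class $\alpha$ it vanishes, as it does for the identity.

None of the fixed points in the class $\alpha$ lies on the boundary. The circle over $p$ has no fixed point at all, since $D\phi^1_H(p)$ has no positive eigenvalue when $\mu(p)$ is even. On the circle over a point of $X_k$, the class of a fixed point is a power of that circle. It is therefore either trivial, or non-trivial in $\Sigma\setminus X_k$, and in both cases it differs from $\alpha$.

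Hence the sum of $(-1)^{\mu(x)}$ over the orbits $x\in P\setminus Y$ in the class $\alpha$ is zero. For $i<k$ we have $Y\subset P_i$, so $u_i$ and $v_i$ are in the same class by \eqref{eq:parallel}, and their contributions cancel. The orbit $q$ contributes $-1$. So some $x\in P_k\setminus X_k$ is in the class $\alpha$. By (U2) the set $X_k\cup\{x\}$ is unlinked, which contradicts the maximality of $X_k$.
\end{proof}

Thus $X$ is a maximal unlinked set containing $P^\infty(H)$, and Theorem~\ref{theo:CG} applies to it. Linking numbers between points of $X$ vanish. On the other hand,
\begin{equation}\label{eq:detect}
\text{for every }x\in P\setminus X\text{ there is }z\in X\text{ with }\ell(x,z)\neq0 .
\end{equation}
Indeed, $x(0)$ lies on a leaf, so $x$ meets a Floer cylinder from some $z\in X$ to some $z'\in X$. Lemma~\ref{lem:positivity} then gives $\ell(z,x)<\ell(z',x)$.

\subsection{The extreme values of the action}

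Let $d$ be the operator on $\Q\langle X\rangle$ whose matrix is the restriction to $X\times X$ of the matrix of $\partial$.

\begin{lemma}\label{lem:subcomplex}
We have $d^2=0$. The bars of the complex $(\Q\langle X\rangle,d)$ are the infinite bars and the accepted bars of $H$.
\end{lemma}

\begin{proof}
Let $x,y\in X$ and $z\in P$ satisfy $\langle\partial x,z\rangle\langle\partial z,y\rangle\neq0$. Their indices are $\mu(x)=2$, $\mu(z)=1$ and $\mu(y)=0$. By Lemma~\ref{lem:positivity} we have $\ell(z,x)=\ell(z,y)=0$, and $0=\ell(x,z')\leq\ell(z,z')\leq\ell(y,z')=0$ for $z'\in X\setminus\{x,y,z\}$. So $z\in X$ by \eqref{eq:detect}, and $d^2=0$ follows from $\partial^2=0$.

Let $d_k$ be the restriction of the matrix of $\partial_k$ to $X_k\times X_k$. If the $k$-th bar is accepted, then \eqref{eq:gauss} shows that $d_k$ is obtained from $d_{k-1}$ by one step of the elimination of Section~\ref{sec:barcodes}. It remains to check that $d_k=d_{k-1}$ otherwise.

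If $d_k\neq d_{k-1}$ for a bar which is not accepted, then \eqref{eq:gauss} and Lemma~\ref{lem:succ} provide $x,y\in X_k$ with $x\succ_{P_{k-1}}v_k$ and $u_k\succ_{P_{k-1}}y$. As $x$ and $y$ have consecutive indices in $\{0,1,2\}$, the corresponding $\kappa$ is zero. By Lemma~\ref{lem:equal} we get $\ell(v_k,y)=\ell(u_k,y)=0$ and
\[
0=\ell(x,z)\leq\ell(v_k,z)=\ell(u_k,z)\leq\ell(y,z)=0\qquad\text{for }z\in X_k\setminus\{x,y\}.
\]
Property (ii) of $x\succ v_k$ now gives $v_k\sim_{X_k}x^0$. By (U3) the bar is accepted, a contradiction.
\end{proof}

Let $x_+$ and $x_-$ be the orbits of index $2$ and $0$ in $P^\infty(H)$. Their actions are $c([\Sigma],H)$ and $c(\pt,H)$.

\begin{lemma}\label{lem:extreme}
We have $\A(x_-)\leq\A(x)\leq\A(x_+)$ for all $x\in X$.
\end{lemma}

\begin{proof}
Consider the foliation of Theorem~\ref{theo:CG}. The index strictly decreases along each leaf. So the saddles have index $1$, and no leaf joins two saddles. Only finitely many leaves have index difference one, so the sources have index $2$ and the sinks have index $0$. The action also decreases along leaves. Its maximum on $X$ is therefore attained at a source, and its minimum at a sink.

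Let $(f_x)_{x\in X}$ be a normal basis for $d$. By Lemma~\ref{lem:subcomplex}, $f_{x_+}$ is a cycle. Write it as $\sum a_xx$, the sum running over the sources. Each saddle has exactly two incoming leaves. If they come from $x$ and $x'$, the equation $df_{x_+}=0$ gives $a_x=\pm a_{x'}$. The graph formed by the sources and the stable manifolds of the saddles is connected, being the 1--skeleton of a cell decomposition of $\Sigma$. Since $a_{x_+}=1$, every source occurs in $f_{x_+}$. So every source has action at most $\A(x_+)$.

Similarly, let $\theta$ be the linear form which gives the coefficient of $f_{x_-}$ in the normal basis. It vanishes on the image of $d$ and on the generators of action less than $\A(x_-)$, and $\theta(x_-)=1$. The same argument with the outgoing leaves of the saddles shows that $\theta(y)=\pm1$ for every sink $y$. So every sink has action at least $\A(x_-)$.
\end{proof}

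Every spectral invariant is the action of a point of $P^\infty(H)\subset X$. Theorem~\ref{theo:main} is thus proved for generic $H$.

\subsection{From generic Hamiltonians to any Hamiltonian}\label{sec:limit}

Let $H$ be any smooth Hamiltonian. Choose generic Hamiltonians $H_n\to H$ in the $C^\infty$ topology such that every point of $P(H)$ is a limit of points $x_n\in P(H_n)$. To do so, take a finite $\frac1n$--dense subset of $P(H)$. Make these orbits non-degenerate by adding a small function which vanishes along them together with its differential. Then make a much smaller generic perturbation.

Let $X^{(n)}$ be the set constructed above for $H_n$. After passing to a subsequence, $X^{(n)}$ converges in the Hausdorff topology to a compact set $X\subset P(H)$.

A finite subset of $X$ is a braid which is a uniform limit of trivial braids, and so it is trivial. Hence $X$ is unlinked by (U1).

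To see that $X$ is maximal, let $x\in P(H)\setminus X$ and take $x_n\in P(H_n)$ tending to $x$. For large $n$ we have $x_n\notin X^{(n)}$, so \eqref{eq:detect} gives $z_n\in X^{(n)}$ with $\ell(x_n,z_n)\neq0$. A subsequence of $(z_n)$ tends to some $z\in X$. Since $z\neq x$, the linking number passes to the limit, and $\ell(x,z)\neq0$. So $X\cup\{x\}$ is not unlinked.

Finally, $c(a,H_n)\to c(a,H)$ for every $a\neq0$, and $\A_{H_n}(x_n)\to\A_H(x)$ whenever $x_n\to x$. Hence each $c(a,H)$ belongs to $\A_H(X)$, and Lemma~\ref{lem:extreme} gives $\A_H(X)\subset[c(\pt,H),c([\Sigma],H)]$. This completes the proof of Theorem~\ref{theo:main}.\qed

\section{Two counter-examples}\label{sec:counter}

We prove Proposition~\ref{prop:counter}. The only properties of spectral invariants that we use are spectrality, the Lipschitz and monotonicity estimates, and their values on $C^2$--small functions. These hold over any field.

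Multiplying $\omega$ and $H$ by the same constant preserves the flow and rescales all actions. So we may assume that $\Sigma$ contains disjoint round disks $D_1$ and $D_2$ of areas $1.1$ and $1$. On each of them, let $s$ denote the area enclosed by a concentric circle. We recall from \cite[Section 2.5]{HLS} the fixed points of a radial Hamiltonian $f(s)$. Apart from the center, they are the points where $f'(s)$ is an integer $k$. Such a point has action $f(s)-ks$ and rotation number $k$. It has linking number $k$ with every other fixed point on or inside its circle.

\subsection{Le Calvez's formula}

The example consists of a mountain standing in a shallow well with a steep wall, next to a second well.

Let $f$ be a smooth function with $f(0)=0.9$, which decreases with slope in $(-1,0)$ until it reaches $0$ at some $s<1$, and vanishes afterwards. Let $K$ be equal to $f(s)$ on $D_1$, to $-f(s)$ on $D_2$, and to $0$ elsewhere. For $0<t\leq1$ the spectrum of $tK$ is $\{0,\pm0.9\,t\}$. By continuity from small $t$, we get $c([\Sigma],K)=0.9$ and $c(\pt,K)=-0.9$.

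Let $W$ be a non-decreasing function of $s$ on $D_1$, equal to $-0.1$ for $s\leq1$ and to $0$ near $\partial D_1$, extended by zero. Put $H=K+W$. Since $K-0.1\leq H\leq K$,
\[
c([\Sigma],H)\geq0.8,\qquad c(\pt,H)\leq-0.9,\qquad\gamma(\phi_H^1)\geq1.7 .
\]

The slope of $W$ exceeds $1$ somewhere. Let $s_0\in(1,1.1)$ be the largest $s$ with $W'(s)=1$, and let $p$ be a point of the circle $s=s_0$ in $D_1$. It is a fixed point, with action $W(s_0)-s_0\in[-1.2,-1]$. It is linked with every other fixed point on or inside this circle. All the remaining fixed points are critical points of $H$, with action in $[-0.9,0]$.

So on a maximal unlinked set containing $p$ the action has oscillation at most $1.2$. Formula \eqref{eq:LC} fails for $H$.

\subsection{The invariant $\cN$}

We now change the rotation number of $p$. Let $F$ be a compactly supported function on $\R^2$ whose flow, near the origin, is the rotation making $-2$ turns in unit time. In a Darboux chart centered at $p$ put $F_r(z)=r^2F(z/r)$, and let
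\[
H_r(t,z)=H(z)+F_r(\phi_H^{-t}(z)).
\]
The flow of $H_r$ is $\phi_H^t\circ\phi_{F_r}^t$. The point $p$ is still fixed, with the same orbit, and its rotation number is now $1-2=-1$. So $p$ belongs to one of the sets $Y$ which appear in the definition of $\cN(H_r)$; see \cite[Section 2.2]{HLS}.

As $r\to0$, we have $H_r\to H$ uniformly, and the orbits which start in the support of $F_r$ converge in $C^1$ to the orbit of $p$. Hence, for small $r$, every fixed point in this support has negative action. The fixed points outside the support are fixed points of $\phi_H^1$, with the same orbits and actions. Those which are unlinked with $p$ therefore have action at most $0$. We conclude that, for small $r$,
\[
\cN(H_r)\leq\sup_Y\A_{H_r}\leq0<0.7\leq c([\Sigma],H_r).
\]
This completes the proof of Proposition~\ref{prop:counter}.\qed

\end{document}
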